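\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand\labelenumi{(\roman{enumi})}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\qand}{\quad\textrm{and}\quad}
\newcommand{\synopsis}[1]{\begin{quote}\emph{#1}\end{quote}\medskip}

\title{Meyer's Theorem for Strong Approximate Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
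We prove that every strong approximate lattice in a locally compact second countable group is contained in a model set and commensurable with it. The ambient group need not be amenable or linear. The proof carries over to infinite measure a method by which Bj\"orklund and Fish compare action sets with product sets in compact groups.

The same method gives versions of Lagarias's theorem and of Kneser's inequality for invariant point processes in all unimodular groups. Examples show that the form of these conclusions cannot be improved.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

A lattice is a discrete subgroup whose space of translates carries an invariant probability measure. Replacing subgroups by approximate subgroups in this description leads to a class of aperiodic sets which contains the standard models of quasicrystals. The basic recipe for making such sets is to cut a strip out of a lattice in a larger group and to project it. We show that, up to commensurability, there is no other recipe.

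Throughout, $G$ is a locally compact second countable (lcsc) group with left Haar measure $m_G$. A subset of $G$ is \emph{locally finite} if it has finitely many points in each compact set.

\begin{definition}[Strong approximate lattices]
A set $\Lambda\subset G$ is an \emph{approximate subgroup} if $e\in\Lambda=\Lambda^{-1}$ and $\Lambda^2\subset F\Lambda$ for some finite $F\subset G$. Its \emph{hull} is the closure of $\{g\Lambda : g\in G\}$ in the space of closed subsets of $G$, with the Chabauty--Fell topology. A locally finite approximate subgroup is a \emph{strong approximate lattice} if its hull carries a $G$-invariant probability measure which gives no mass to the empty set.

Two subsets of $G$ are \emph{commensurable} if each is covered by finitely many left translates of the other.
\end{definition}

\begin{definition}[Model sets]
A \emph{cut-and-project scheme} over $G$ is a triple $(\Gamma,H,\tau)$, where
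\begin{itemize}
\item $\Gamma$ is a countable subgroup of $G$ and $H$ is an lcsc group,
\item $\tau:\Gamma\to H$ is a homomorphism with dense image,
\item the graph of $\tau$ is a lattice in $G\times H$.
\end{itemize}
The \emph{model sets} of the scheme are the sets $\tau^{-1}(W)$, where $W\subset H$ is compact with non-empty interior.
\end{definition}

All model sets of one scheme are commensurable, and some of them are strong approximate lattices (see Appendix \ref{app}). The problem is to reverse this construction, that is, to recover $H$ and $\tau$ from $\Lambda$ alone.

Let us recall what is known. Meyer \cite{Me} solved the problem for relatively dense approximate subgroups of abelian groups. Bj\"orklund and Hartnick \cite{BH} introduced several notions of approximate lattice in general groups, among them the one above, and asked whether Meyer's theorem extends. Machado showed that it does for nilpotent Lie groups \cite{Ma1} and then for all amenable groups \cite{Ma2}. Using cocycle superrigidity, he also treated strong approximate lattices in semisimple algebraic groups of higher rank \cite{Ma3}. Hrushovski \cite{Hr2} settled the semisimple case without a rank assumption, and Machado \cite{Ma4} gave a structure theorem in linear groups over local fields.

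Hrushovski also found relatively dense, locally finite approximate subgroups which are \emph{not} commensurable with a model set \cite{Hr2}. So relative denseness is not the right hypothesis in general. This leaves the question for strong approximate lattices, which to our knowledge has been open beyond classes of groups such as those just listed. Our first theorem answers it.

\begin{theorem}\label{meyer}
Let $\Lambda$ be a strong approximate lattice in an lcsc group $G$, and let $\Gamma$ be the group generated by $\Lambda$. Then there are a cut-and-project scheme $(\Gamma,H,\tau)$ and compact identity neighbourhoods $U,W\subset H$ such that
\[
\Lambda\subset\tau^{-1}(W)\qand \tau^{-1}(U)\subset\Lambda^{12}.
\]
In particular, $\Lambda$ is commensurable with every model set of this scheme.
\end{theorem}

\subsection{Main dynamical results}

Our arguments apply to invariant random sets which are not assumed to come from an approximate subgroup. The setting is as follows:
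\begin{itemize}
\item $G$ is a unimodular lcsc group;
\item $P$ is a random non-empty locally finite subset of $G$, whose law $\mu$ is invariant and ergodic under left translations;
\item the \emph{intensity} $\iota$, defined by $\bE|P\cap V|=\iota\, m_G(V)$ for Borel sets $V$, is finite.
\end{itemize}
We call such a $P$ an \emph{ergodic point process}. The hitting times of a separated cross section in an ergodic probability measure-preserving action are an example.

There are two difference sets to consider. The first is $P^{-1}P$. A set $\Lambda\subset G$ is \emph{translation bounded} if $\sup_g|\Lambda\cap gK|<\infty$ for every compact $K$. This is weaker than being uniformly discrete.

\begin{theorem}\label{lagarias}
For an ergodic point process $P$, the following are equivalent.
\begin{enumerate}
\item There is a translation bounded set $\Lambda$ such that $P^{-1}P\subset\Lambda$ almost surely.
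\item There are a model set $S$ and a finite set $F\subset G$ such that, almost surely, $P\subset gSF$ for some $g\in G$.
\end{enumerate}
\end{theorem}

\begin{remark}
For Delone sets in $\bR^d$ with uniformly discrete difference set, the corresponding statement is the theorem of Lagarias \cite{La}. Lev and Olevskii \cite{LO} weakened its hypothesis to a density bound; see also \cite{Ko}. Machado \cite{Ma5} proved versions for amenable groups and for simple algebraic groups of higher rank.
\end{remark}

The second difference set is $PP'^{-1}$, where $P'$ is an independent copy of $P$. We denote its intensity by $\iota_2\in[\iota,\infty]$. Points are counted without multiplicity, so $\iota_2/\iota$ is a doubling constant. Up to normalization, $\iota_2$ is the total mass of the intersection space of Bj\"orklund, Hartnick and Karasik \cite{BHK}, studied under the name intersection covolume in \cite{ABC}.

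We say that $P$ has \emph{countable type} if $P^{-1}P$ is almost surely contained in a fixed countable set. In this case $\iota_2$, when finite, is the measure of a product set in a locally compact group.

\begin{theorem}\label{doubling}
Let $P$ be an ergodic point process of countable type. Then $\iota_2<\infty$ if and only if $P^{-1}P$ is almost surely contained in a fixed model set. In that case there are a cut-and-project scheme $(\Gamma,H,\tau)$ and a relatively compact Borel set $I\subset H$ such that
\begin{enumerate}
\item almost surely, $P\subset g\,\tau^{-1}(hI)$ for some $(g,h)\in G\times H$;
\item $\iota\le m_H(I)$ and $\iota_2=m_H(II^{-1})$,
\end{enumerate}
where the Haar measure $m_H$ gives the graph of $\tau$ covolume one.
\end{theorem}

From this we deduce a statement about all ergodic point processes. Its second part is an analogue of Kneser's inequality.

\begin{theorem}\label{gap}
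Let $P$ be an ergodic point process.
\begin{enumerate}
\item If $\iota_2<\infty$, there are finitely many model sets such that $P$ is almost surely covered by at most $\iota_2/\iota$ left translates of them.
\item If $\iota_2<2\iota$, there is a lattice in $G$ such that $P$ is almost surely covered by finitely many of its left cosets.
\end{enumerate}
\end{theorem}

\begin{remark}
Through Theorem \ref{doubling}, any lower bound for product sets in $H$ becomes a lower bound for $\iota_2$. One may for instance use the Brunn--Minkowski inequality of Jing, Tran and Zhang \cite{JTZ}. We do not classify the processes with $\iota_2=2\iota$.
\end{remark}

\subsection{Applications to approximate subgroups}

The measure in Theorem \ref{meyer} does not have to live on the hull.

\begin{theorem}\label{meyer2}
Let $\Lambda$ be a locally finite approximate subgroup of an lcsc group $G$. Suppose that there is a random non-empty closed set $P\subset G$, with left-invariant law, such that $P^{-1}P\subset\Lambda^2$ almost surely. Then the conclusion of Theorem \ref{meyer} holds.
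\end{theorem}

It follows that the lack of an invariant measure is the only obstruction to Meyer's theorem.

\begin{corollary}\label{char}
For a locally finite approximate subgroup $\Lambda$ of an lcsc group, the following are equivalent.
\begin{enumerate}
\item $\Lambda$ is commensurable with a strong approximate lattice.
\item $\Lambda$ is contained in a model set and commensurable with it.
\item $\Lambda$ is commensurable with a model set.
\end{enumerate}
\end{corollary}

\subsection{Counterexamples}

Theorem \ref{lagarias} involves right translates of a model set, and Theorem \ref{gap} involves left translates. In non-abelian groups neither can be dispensed with, and neither of the two smallness conditions implies the other. The constant $2$ is also optimal.

\begin{proposition}\label{examples}
There are ergodic point processes with the following properties.
\begin{enumerate}
\item In $\bR^2\rtimes SO(2)$: the set $P^{-1}P$ is a fixed translation bounded set, but $P$ lies in no left translate of a model set, and $\iota_2=\infty$.
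\item In $SL_2(\bR)$: we have $\iota_2<\infty$, but $P$ does not have countable type.
\item In $\bR$: we have $\iota_2=2\iota$, but $P$ is not covered by finitely many cosets of any lattice.
\end{enumerate}
\end{proposition}

\subsection{About the proofs}

The starting point is an idea of Bj\"orklund and Fish \cite[Sections 2, 4 and 5]{BF}. Let a countable group $\Gamma$ act ergodically on a probability space $Y$. They observe that action sets are sections of invariant sets of the form $\Gamma(A\times B)\subset Y\times Y$. Such sets are measurable over the Kronecker--Mackey factor, which is a homogeneous space of a compact group. Replacing $A$ and $B$ by their shadows in this factor turns the action set into a product set.

A point process of countable type gives an action of a countable subgroup $\Gamma<G$ on a space $Y$ whose measure is usually infinite. The random set itself is a set of return times to a subset $T\subset Y$ of finite measure. For an approximate lattice, the sections $D_y$ of $D=\Gamma(T\times T)$ still have finite measure. The map $y\mapsto D_y$ is then an equivariant map into the measure algebra of $Y$, on which $\Gamma$ acts by isometries. Since $D$ is symmetric, the image measure is locally finite, and this makes its support locally compact. The group $H$ is the closure of $\Gamma$ in the isometry group of this support. No invariant mean on $\Gamma$ is needed, in contrast with the constructions of locally compact models in \cite{Hr1,MW}.

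Under the hypothesis of Theorem \ref{lagarias}, the sections of $\Gamma(T\times T)$ may have infinite measure. We then find a smaller invariant set by an energy estimate and a convexity argument in Hilbert space.

Several ingredients have earlier forms. Sections of invariant sets are a classical source of isometric factors (see \cite{GW}), and the passage from an invariant measure to local compactness goes back to Weil \cite{We}. Baake and Moody \cite{BM} built internal groups in the abelian case by completing a metric defined by densities. The space on which we estimate the energy is essentially the intersection space of \cite{BHK}. The estimate itself is modelled on the one for finite sets \cite{Ta}, and the convexity argument is that of Alaoglu and Birkhoff \cite{AB}.

\section{Preliminaries}\label{sec:prel}

Let $P$ be an ergodic point process in a unimodular lcsc group $G$. The locally finite subsets of $G$ form a standard Borel space, whose $\sigma$-algebra is generated by the counting functions.

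\subsection{Intensities}

For a countable set $A\subset G$, define $\iota_A\in[0,\infty]$ by
\[
\bE|PA^{-1}\cap V|=\iota_A\, m_G(V).
\]
For finite $A$ this makes sense by uniqueness of Haar measure, and the general case follows by monotone convergence. Unimodularity gives $\iota_{gA}=\iota_A$. By ergodicity, $\iota_{P'}$ is therefore almost surely constant, and the constant is $\iota_2$.

\begin{lemma}\label{finite}
If $P^{-1}P\subset\Lambda$ almost surely and $A\Lambda A^{-1}$ is locally finite, then $\iota_A<\infty$.
\end{lemma}

\begin{proof}
If $x,x'\in PA^{-1}\cap V$, then $x^{-1}x'\in A\Lambda A^{-1}\cap V^{-1}V$. Hence
\begin{equation}\label{count}
|PA^{-1}\cap V|\le|A\Lambda A^{-1}\cap V^{-1}V|,
\end{equation}
and the right side is finite for compact $V$.
\end{proof}

\subsection{The transversal action}\label{subsec:trans}

Suppose that $\Gamma<G$ is a countable subgroup with $P^{-1}P\subset\Gamma$ almost surely. Let $X$ be the space of non-empty locally finite sets $P$ with this property, and put
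\[
Y=\{y\in X : y\subset\Gamma\}\qand T=\{y\in Y: e\in y\}.
\]
The group $\Gamma$ acts on $Y$ by left translations, and
\begin{equation}\label{return}
y\in\gamma T\iff\gamma\in y .
\end{equation}
We let $G$ act on $G\times Y$ by left translation of the first coordinate, and $\Gamma$ by
\[
\gamma(g,y)=(g\gamma^{-1},\gamma y).
\]
These actions commute. The second one is free, and its orbits are the fibres of the surjection $q:G\times Y\to X$ given by $q(g,y)=gy$. A Borel choice of a point $p(P)\in P$ gives a Borel fundamental domain $\cF=\{(g,y): g=p(gy)\}$ for $\Gamma$.

The next lemma is a form of the standard construction of the transverse measure.

\begin{lemma}\label{transverse}
There is a $\sigma$-finite measure $\nu$ on $Y$ such that
\begin{equation}\label{unfold}
\int_{G\times Y}f\,d(m_G\otimes\nu)=\int_X\sum_{\omega\in q^{-1}(P)}f(\omega)\,d\mu(P)
\end{equation}
for all Borel $f\ge0$. It has the following properties.
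\begin{enumerate}
\item $\cF$ has measure one, and $\nu(AT)=\iota_A$ for all $A\subset\Gamma$. In particular, $\nu(T)=\iota$.
\item A $\Gamma$-invariant Borel set $Y'\subset Y$ is conull if and only if $GY'$ is $\mu$-conull.
\item $\nu$ is $\Gamma$-invariant and ergodic.
\end{enumerate}
\end{lemma}

\begin{proof}
The right side of \eqref{unfold} defines a measure $\tilde\mu$ on $G\times Y$ which is invariant under $G$ and $\Gamma$, and $\tilde\mu(\cF)=1$. The points of $q^{-1}(P)$ in $V\times AT$ are the pairs $(g,g^{-1}P)$ with $g\in PA^{-1}\cap V$. Thus $\tilde\mu(V\times AT)=\iota_Am_G(V)$.

In particular, if $B$ is a Borel subset of some $\gamma T$, then $V\mapsto\tilde\mu(V\times B)$ is a left-invariant Radon measure, and so a multiple of $m_G$. The sets $\gamma T$ cover $Y$. Hence $\tilde\mu=m_G\otimes\nu$ for a $\sigma$-finite measure $\nu$, and (i) holds. Since $\tilde\mu$ is $\Gamma$-invariant and $m_G$ is right-invariant, $\nu$ is $\Gamma$-invariant.

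If $Y'$ is invariant, then $GY'=\{P:p(P)^{-1}P\in Y'\}$ is a $G$-invariant Borel set whose preimage under $q$ is $G\times Y'$. Now \eqref{unfold} gives (ii), and the ergodicity of $\nu$ follows from that of $\mu$.
\end{proof}

By (ii), we may remove invariant null sets from $Y$, and we do so without changing notation. For example, if $P^{-1}P\subset\Lambda$ almost surely, we assume that $y^{-1}y\subset\Lambda$ for all $y\in Y$. Then \eqref{return} gives
\begin{equation}\label{overlap}
\gamma AT\cap AT\ne\emptyset\ \Longrightarrow\ \gamma\in A\Lambda A^{-1}
\qquad(\gamma\in\Gamma,\ A\subset\Gamma).
\end{equation}

\section{The section trick}\label{sec:trick}

\synopsis{The sections of a symmetric invariant relation, if they have finite measure, form a locally compact metric space. We obtain the internal group from its isometries.}

In this section, $\Gamma$ is any countable group acting ergodically by measure-preserving Borel bijections on a standard $\sigma$-finite measure space $(Y,\nu)$.

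Let $D\subset Y\times Y$ be a Borel set which is symmetric and invariant under the diagonal action. Its sections $D_y=\{y':(y,y')\in D\}$ satisfy $D_{\gamma y}=\gamma D_y$. By ergodicity, $\nu(D_y)$ is almost everywhere equal to a constant $\delta$. If $0<\delta<\infty$, we call $D$ a \emph{relation of finite width} $\delta$. We fix such a relation.

\subsection{The space of sections}

The sets of finite measure in $Y$, taken modulo null sets, form a complete separable metric space under $d(E,E')=\nu(E\triangle E')$. The group $\Gamma$ acts on it by isometries. The map
\[
\sigma(y)=D_y
\]
is equivariant, and it is Borel by Fubini's theorem. Let $\rho=\sigma_*\nu$, and let $Z$ be the support of $\rho$. Then $Z$ is complete, $\Gamma$-invariant and $\rho$-conull, so we may assume that $\sigma(Y)\subset Z$. All members of $Z$ have measure $\delta$, and therefore
\begin{equation}\label{metric}
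\nu(E\cap E')=\delta-\tfrac12 d(E,E')\qquad(E,E'\in Z).
\end{equation}

\begin{lemma}\label{lc}
Every $\Gamma$-orbit in $Z$ is dense. For $E\in Z$ and $t>0$, the set
\[
N_t(E)=\{E'\in Z:\nu(E\cap E')\ge t\}
\]
is compact, and $\rho(N_t(E))\le\delta^2/t$. In particular, $Z$ is locally compact and $\rho$ is a Radon measure.
\end{lemma}

\begin{proof}
If $O\subset Z$ is open and non-empty, then $\sigma^{-1}(\Gamma O)$ is conull by ergodicity. Letting $O$ run through a countable base, we find one dense orbit. As the action is isometric, all orbits are dense. Consequently every open ball of radius $r$ in $Z$ contains a translate of one fixed ball of radius $r/2$. So there is $b(r)>0$ such that all these balls have $\rho$-measure at least $b(r)$.

The symmetry of $D$ gives
\[
\int_Y\nu(E\cap D_y)\,d\nu(y)=\int_E\nu(D_{y'})\,d\nu(y')=\delta^2 ,
\]
and the bound on $\rho(N_t(E))$ follows from Markov's inequality.

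Let $r\le t/2$, and consider a $2r$-separated subset of $N_t(E)$. The open balls of radius $r$ about its points are disjoint and lie in $N_{t/2}(E)$. The subset thus has at most $2\delta^2/(t\,b(r))$ points. Hence $N_t(E)$ is totally bounded, and being closed, it is compact. For $t<\delta$ it is a neighbourhood of $E$ by \eqref{metric}.
\end{proof}

\subsection{The internal group}

The isometry group of a locally compact space need not be locally compact; an infinite set with the discrete metric is an example. We therefore split $Z$ into pieces.

Fix $0<\theta<\delta$, and call $E,E'\in Z$ \emph{adjacent} if $\nu(E\cap E')>\theta$. Let $\cO^n(E)$ be the set of points which can be reached from $E$ by $n\ge1$ steps between adjacent points. These sets are open and increase with $n$.

They are also relatively compact. Indeed, a relatively compact set is covered by finitely many balls of radius $\theta/2$, with centres $E_i$ say. Every point adjacent to that set then lies in the compact set $\bigcup_iN_{\theta/2}(E_i)$, and the claim follows by induction on $n$.

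We call $\bigcup_n\cO^n(E)$ the \emph{component} of $E$. The components are open and partition $Z$, so they are also closed. Since orbits are dense, $\Gamma$ permutes them transitively.

\begin{proposition}\label{group}
Let $Z_1$ be a component, let $E_0\in Z_1$, and let $\Gamma_1$ be the stabilizer of $Z_1$ in $\Gamma$. Let $\tau:\Gamma_1\to\operatorname{Isom}(Z_1)$ be the action, and let $H$ be the closure of $\tau(\Gamma_1)$ for pointwise convergence. Then:
\begin{enumerate}
\item $H$ is lcsc, and the orbit map $h\mapsto hE_0$ is proper and onto $Z_1$. It identifies $Z_1$ with $H/L$, where $L$ is a compact subgroup.
\item The restriction of $\rho$ to $Z_1$ is the image of a left Haar measure $m_H$ under the orbit map.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The isometry group of a separable metric space is a second countable topological group. By \eqref{metric}, isometries preserve adjacency.

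Let $K\subset Z_1$ be compact, so that $K\subset\cO^k(E_0)$ for some $k$. Let $(h_j)$ be a sequence of isometries with $h_jE_0\in K$. Then also $h_j^{-1}E_0\in\cO^k(E_0)$. For $E\in\cO^n(E_0)$, the points $h_j^{\pm1}E$ thus stay in the relatively compact set $\cO^{n+k}(E_0)$. By the Arzel\`a--Ascoli theorem, both $h_j$ and $h_j^{-1}$ converge pointwise along a subsequence, and the limits are mutually inverse isometries.

So the orbit map of $\operatorname{Isom}(Z_1)$ is proper, and this group is locally compact. The same then holds for $H$. The orbit $HE_0$ is closed, and it contains $\Gamma_1E_0=\Gamma E_0\cap Z_1$, which is dense in $Z_1$. This proves (i).

(ii) For $f\in C_c(Z_1)$, the function $h\mapsto\int f\circ h\,d\rho$ is continuous on $H$ and constant on $\tau(\Gamma_1)$. So $\rho$ restricts to a non-zero $H$-invariant Radon measure on $H/L$. Such a measure is the image of a left Haar measure.
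\end{proof}

For the relations that matter most to us, there is only one component.

\begin{lemma}\label{connected}
Let $B\subset Y$ be a Borel set such that $D=\Gamma(B\times B)$ has finite width. Suppose that $\Gamma$ is generated by the elements $\gamma$ with $\nu(B\cap\gamma B)>0$. If $\theta<\nu(B)$, then $Z_1=Z$ and $\Gamma_1=\Gamma$, and $\sigma(B)$ is relatively compact.
\end{lemma}

\begin{proof}
We have $B\subset D_y$ for $y\in B$, so any two points of $\sigma(B)$ are adjacent. Hence $\sigma(B)$ is relatively compact and lies in one component. This component is preserved by each $\gamma$ for which $\gamma B$ meets $B$, and thus by all of $\Gamma$. By transitivity it is the only component.
\end{proof}

\section{How to find the lattice}\label{sec:lattice}

\synopsis{For the transversal action of a point process, the homomorphism of the previous section defines a cut-and-project scheme.}

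Let $(Y,\nu)$ be as in Subsection \ref{subsec:trans}. Let $D$ be a relation of finite width on $Y$, and keep the notation of Proposition \ref{group}.

\begin{proposition}\label{lattice}
The group $H$ is unimodular, and the graph of $\tau:\Gamma_1\to H$ is a lattice of covolume one in $G\times H$. Thus $(\Gamma_1,H,\tau)$ is a cut-and-project scheme.
\end{proposition}

\begin{proof}
Let $V\subset G$ and $U\subset H$ be compact identity neighbourhoods. Put
\[
\Omega=V\times\sigma^{-1}(UE_0)\qand\Omega'=VV^{-1}\times\sigma^{-1}(U^2E_0).
\]
The set $\Omega$ has positive measure and $\Omega'$ has finite measure. By \eqref{unfold}, there is $\omega\in\Omega$ whose $\Gamma$-orbit meets $\Omega'$ in a finite set. But $\gamma\omega\in\Omega'$ whenever $\gamma\in\Gamma_1\cap V$ and $\tau(\gamma)\in U$. Since $\Gamma$ acts freely, there are only finitely many such $\gamma$. So the graph is discrete.

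Put $Y_1=\sigma^{-1}(Z_1)$. If $(\gamma_i)$ represents $\Gamma/\Gamma_1$, then the sets $\gamma_iY_1$ partition $Y$. Therefore
\[
\bigcup_i\gamma_i^{-1}\big(\cF\cap(G\times\gamma_iY_1)\big)
\]
is a fundamental domain of measure one for $\Gamma_1$ on $G\times Y_1$. All other Borel fundamental domains then have measure one too.

The action $\gamma(g,E)=(g\gamma^{-1},\gamma E)$ of $\Gamma_1$ on $G\times Z_1$ is free. It is also proper, because the graph is discrete and $L$ is compact. So it has a Borel fundamental domain. The preimage of this domain in $G\times Y_1$ is again a fundamental domain, whence its $m_G\otimes\rho$-measure is one.

Now lift the domain to $G\times H$ and invert the first coordinate. We obtain a fundamental domain of left Haar measure one for the graph of $\tau$, acting by left multiplication. Its right translates are also fundamental domains and so have the same measure. Hence $G\times H$ is unimodular, and the graph is a lattice of covolume one.
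\end{proof}

\section{Difference sets versus product sets in the internal group}\label{sec:shadow}

\synopsis{We replace the transversal by its shadow in the internal group, and express $\iota_2$ as the Haar measure of a product set.}

Let $P$ have countable type, and suppose that $\iota_2<\infty$. Start with any countable group as in Subsection \ref{subsec:trans}. By \eqref{return}, almost every $y$ satisfies $y^{-1}y\subset\{\gamma:\nu(T\cap\gamma T)>0\}$. The number $\nu(T\cap\gamma T)=2\iota-\iota_{\{e,\gamma\}}$ does not depend on the group chosen. We may therefore take $\Gamma$ to be generated by the elements $\gamma$ for which it is positive.

Let $D=\Gamma(T\times T)$. By \eqref{return}, its sections are the action sets
\[
D_y=yT .
\]
By Lemma \ref{transverse}, $D$ has width $\iota_2$. Lemma \ref{connected} and Proposition \ref{lattice} give a cut-and-project scheme $(\Gamma,H,\tau)$ and a map $\sigma:Y\to Z=H/L$ for which $\sigma(T)$ is relatively compact. We identify subsets of $H/L$ with right $L$-invariant subsets of $H$.

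\begin{lemma}\label{measurable}
There is a Borel set $J\subset H/L$ with $m_H(J)=\iota_2$ such that $hE_0=\sigma^{-1}(hJ)$, modulo null sets, for all $h\in H$.
\end{lemma}

\begin{proof}
The operator $Rf(y)=\int_{D_y}f\,d\nu$ on $L^2(\nu)$ is bounded by Schur's test, and it is self-adjoint. Let $Q$ be the orthogonal projection onto the functions which factor through $\sigma$. Since $Rf(y)$ depends only on $\sigma(y)$, we have $R=QR$. Taking adjoints gives $R=RQ$. Testing this on a countable dense set of functions shows that $Q\chi_{D_y}=\chi_{D_y}$ for almost every $y$.

The set of $E\in Z$ with $Q\chi_E=\chi_E$ is thus closed and conull, so it is all of $Z$. Write $E=\sigma^{-1}(\widehat E)$. The map $E\mapsto\widehat E$ is a $\Gamma$-equivariant isometry from $Z$ into the measure algebra of $H/L$. The group $H$ acts continuously on both spaces, so this map is $H$-equivariant. Take $J=\widehat{E}_0$.
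\end{proof}

The use of density points in the next proof follows \cite[Section 4]{BF}.

\begin{proposition}\label{shadow}
There is a relatively compact Borel set $I\subset H$ such that
\[
\iota\le m_H(I),\qquad \iota_2=m_H(II^{-1}),
\]
and such that almost every $y\in Y$ satisfies $y\subset\tau^{-1}(hI)$ whenever $\sigma(y)=hE_0$.
\end{proposition}

\begin{proof}
The measure $\sigma_*(\nu|_T)$ has a density with respect to $\rho$, with values in $[0,1]$. Let $C$ be the set where this density is positive; this is the \emph{shadow} of $T$. We can take $C$ to be relatively compact, and $m_H(C)\ge\iota$. Modulo null sets, $C$ is the smallest subset of $H/L$ whose preimage contains $T$.

Let $y\in T$ and $\sigma(y)=hE_0$. Then $T\subset D_y=\sigma^{-1}(hJ)$, and so $C\subset hJ$, both modulo null sets. It follows that $m_H(h^{-1}C\setminus J)=0$ for almost every $h\in C$. By Fubini's theorem, the function
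\[
\psi(x)=m_H(\{h\in C: hx\in C\})
\]
vanishes almost everywhere outside $J$. Hence $m_H(\{\psi>0\})\le\iota_2$.

Let $(U_n)$ be compact identity neighbourhoods shrinking to $e$. The functions
\[
x\mapsto m_H(C\cap U_nx)/m_H(U_n)
\]
are right $L$-invariant and converge to $\chi_C$ in $L^1$. After passing to a subsequence, they converge almost everywhere. Let $C'$ be the set of points of $C$ at which the limit is $1$. It is a right $L$-invariant conull Borel subset of $C$. If $x,x'\in C'$ and $n$ is large, then a set of $u\in U_n$ of positive measure satisfies both $ux\in C$ and $ux'\in C$. This means that $\psi(x^{-1}x')>0$. For $I=C'^{-1}$ we conclude that
\[
m_H(I)\ge\iota\qand m_H(II^{-1})\le\iota_2 .
\]
Here $II^{-1}$ is analytic, and so it is measurable.

After removing an invariant null set, we have $\sigma(T)\subset C'$. Let $\sigma(y)=hE_0$ and $\gamma\in y$. Then $\gamma^{-1}y\in T$, so $\tau(\gamma)^{-1}h\in C'$, that is, $\tau(\gamma)\in hI$. This is the asserted inclusion. It also shows that $D_y=yT\subset\sigma^{-1}(hII^{-1})$, whence $\iota_2\le m_H(II^{-1})$.
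\end{proof}

\section{Invariant relations from bounded difference sets}\label{sec:energy}

\synopsis{If $P^{-1}P$ is translation bounded, an energy estimate gives a relation of finite width. Convex hulls in Hilbert space do the work of F\o lner sets.}

Suppose that $P^{-1}P\subset\Lambda$ almost surely, where $\Lambda$ is translation bounded. Let $\Gamma$ be the countable group generated by $\Lambda$. The function
\[
\eta(\gamma)=\nu(T\cap\gamma T)
\]
is bounded by $\iota$, and it vanishes outside $\Lambda$ by \eqref{overlap}.

Fix $u_0\in C_c(G)$ with $u_0\ge0$ and $\int u_0\,dm_G=1$. Let $\cU$ be the convex hull of its left translates. The constant $c=\sup_g\sum_{\lambda\in\Lambda}u_0(g\lambda)$ is finite. For $u,v\in\cU$, the function $\phi_{u,v}(\gamma)=\int u(g)v(g\gamma)\,dm_G(g)$ therefore satisfies
\begin{equation}\label{mass}
\sum_{\lambda\in\Lambda}\phi_{u,v}(\lambda)\le c .
\end{equation}

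For $u\in\cU$ and a Borel set $A\subset T$, put
\[
n_{u,A}(g,y)=\sum_{\gamma\in\Gamma}u(g\gamma)\chi_A(\gamma^{-1}y).
\]
This is the sum of $u\otimes\chi_A$ over a $\Gamma$-orbit, so we may regard it as a function on $X$. By \eqref{unfold},
\begin{equation}\label{moments}
\int n_{u,A}\,d\mu=\nu(A)\qand
\int n_{u,A}\,n_{v,B}\,d\mu=\sum_{\gamma}\nu(A\cap\gamma B)\,\phi_{u,v}(\gamma).
\end{equation}
In particular, these functions lie in $L^2(\mu)$.

We use the following fact twice. If a group acts unitarily on a Hilbert space and preserves a non-empty closed convex set, then it fixes the unique element of least norm in that set.

\begin{lemma}\label{energy}
There is a relation of finite width on $Y$.
\end{lemma}

\begin{proof}
Let $\Gamma$ act on $G\times Y\times Y$ by $\gamma(g,y,y')=(g\gamma^{-1},\gamma y,\gamma y')$. Consider the Hilbert space of $\Gamma$-invariant functions which are square integrable over the fundamental domain $\cF\times Y$. The norm does not depend on the choice of fundamental domain, so $G$ acts unitarily by left translations.

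For $u\in\cU$, let
\[
k_u(g,y,y')=\sum_{\gamma\in y\cap y'}u(g\gamma).
\]
This is the sum of $u\otimes\chi_T\otimes\chi_T$ over a $\Gamma$-orbit. Unfolding one factor gives
\[
\|k_u\|^2=\sum_\gamma\eta(\gamma)^2\phi_{u,u}(\gamma)\le c\,\iota^2 .
\]
In the other direction, \eqref{moments}, \eqref{mass} and two applications of the Cauchy--Schwarz inequality give
\[
\iota^4\le\Big(\int n_{u,T}^2\,d\mu\Big)^2=\Big(\sum_{\lambda\in\Lambda}\eta(\lambda)\phi_{u,u}(\lambda)\Big)^2\le c\,\|k_u\|^2 .
\]
So the convex $G$-invariant set $\{k_u:u\in\cU\}$ is bounded away from zero. Its closure thus contains a $G$-invariant element $k\ne0$.

The function $k$ is an almost everywhere limit of functions $k_u$, so it is non-negative and symmetric in $(y,y')$. By $G$-invariance and Fubini's theorem, it agrees almost everywhere with a function of $(y,y')$ alone. After a change on a null set, this function is Borel, symmetric and $\Gamma$-invariant everywhere. Choose $\varepsilon>0$ so that $D=\{k>\varepsilon\}\subset Y\times Y$ is not null. Almost all its sections have the same measure $\delta>0$. Since $\cF$ has measure one, $\varepsilon^2\delta\le\|k\|^2<\infty$.
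\end{proof}

Apply Section \ref{sec:trick} to this relation, with any $\theta\in(0,\delta)$. Now $Z$ may have infinitely many components, and we need a substitute for Lemma \ref{connected}.

\begin{lemma}\label{bounded}
The support $K\subset Z$ of the measure $\sigma_*(\nu|_T)$ is compact.
\end{lemma}

\begin{proof}
Fix $E_0\in K$. Suppose that $E_1,\dots,E_n\in K$ satisfy $E_j\notin\cO^4(E_i)$ for $i\ne j$. The sets
\[
T_i=T\cap\sigma^{-1}(\cO^1(E_i))\qquad(0\le i\le n)
\]
have positive measure. For $i\ge1$, put $\Lambda_i=\{\gamma:\nu(T_i\cap\gamma T_0)>0\}\subset\Lambda$. If $\gamma\in\Lambda_i$, then $\gamma E_0\in\cO^2(E_i)$. So the sets $\Lambda_i$ are pairwise disjoint.

The closure of $\{n_{u,T_0}:u\in\cU\}$ in $L^2(\mu)$ contains a $G$-invariant function. By ergodicity and \eqref{moments}, this function is the constant $\nu(T_0)$. Choose $u_l\in\cU$ with $n_{u_l,T_0}\to\nu(T_0)$ in $L^2(\mu)$. By \eqref{moments},
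\[
\nu(T_i)\sum_{\gamma\in\Lambda_i}\phi_{u_0,u_l}(\gamma)\ \ge\ \int n_{u_0,T_i}\,n_{u_l,T_0}\,d\mu\ \longrightarrow\ \nu(T_i)\,\nu(T_0).
\]
Divide by $\nu(T_i)$, sum over $i\ge1$ and use \eqref{mass}. We get $n\,\nu(T_0)\le c$.

There is therefore a finite maximal family $E_1,\dots,E_n$ as above. The closed set $K$ is then covered by the relatively compact sets $\cO^4(E_i)$.
\end{proof}

\section{Proofs of the main theorems}

\synopsis{The results on approximate subgroups use only Sections \ref{sec:prel}--\ref{sec:lattice}. Those on point processes also use Sections \ref{sec:shadow} and \ref{sec:energy}.}

\subsection{Proofs of the results on approximate subgroups}

\subsubsection{Proof of Theorem \ref{meyer} assuming Theorem \ref{meyer2}}

The set $\Lambda^2$ is locally finite, and hence closed. So the inclusion $P^{-1}P\subset\Lambda^2$ passes from the translates $P=g\Lambda$ to all their Chabauty--Fell limits. The invariant measure on the hull thus gives a random set as in Theorem \ref{meyer2}. \qed

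\subsubsection{Proof of Theorem \ref{meyer2}}

Each power $\Lambda^k$ is covered by finitely many left translates of $\Lambda$, so it is locally finite. By \eqref{count}, the set $P$ is locally finite and has finite intensity. Passing to an ergodic component, we may assume that its law is ergodic.

We first check that $G$ is unimodular; for strong approximate lattices this is proved in \cite{BH}. Let $V$ be a compact identity neighbourhood. For $\lambda\in\Lambda$, inequality \eqref{count} gives
\[
\iota\,m_G(V\lambda)=\bE|P\lambda^{-1}\cap V|\le|\Lambda^4\cap V^{-1}V| .
\]
As $\Lambda$ is symmetric, the modular function $\Delta$ is bounded on $\Lambda$, and bounded away from zero. So $\inf\Delta(P)$ is a random variable in $(0,\infty)$. Its law is invariant under multiplication by every $\Delta(g)$, which forces $\Delta=1$.

Let $\Gamma$ be generated by $\Lambda$, and form $(Y,\nu)$ as in Subsection \ref{subsec:trans}. By Lemmas \ref{finite} and \ref{transverse}, every set $\Lambda^kT$ has finite measure. Put
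\[
B=\Lambda T\qand D=\Gamma(B\times B).
\]
If $\gamma B$ meets $B$, then $\gamma\in\Lambda^4$ by \eqref{overlap}. Hence
\begin{equation}\label{five}
B\subset D_y\subset\Lambda^5T\qquad(y\in B),
\end{equation}
and $D$ has finite width. For $\lambda\in\Lambda$, the set $B\cap\lambda B$ contains $\lambda T$. So Lemma \ref{connected} applies, and Proposition \ref{lattice} gives a cut-and-project scheme $(\Gamma,H,\tau)$.

Let $K$ be the closure of $\sigma(B)$, which is compact. For each $\lambda\in\Lambda$, the set $\tau(\lambda)K$ meets $K$. Since $H$ acts properly on $Z=H/L$, the set $\tau(\Lambda)$ lies in a compact identity neighbourhood $W$.

Next, take $E_0=D_y$ with $y\in B$, and put
\[
U=\{h\in H: hE_0\in N_{\delta/2}(E_0)\}.
\]
This is a compact identity neighbourhood. If $\tau(\gamma)\in U$, then $\gamma\Lambda^5T$ meets $\Lambda^5T$ by \eqref{five}. So $\gamma\in\Lambda^5\Lambda^2\Lambda^5=\Lambda^{12}$ by \eqref{overlap}.

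Finally, $\Lambda^{12}$ is covered by finitely many left translates of $\Lambda$, and all model sets of the scheme are commensurable by Lemma \ref{modelsets}. So $\Lambda$ is commensurable with each of them. \qed

\subsubsection{Proof of Corollary \ref{char}}

Clearly (ii) implies (iii), and (iii) implies (i) by Lemma \ref{modelsets}.

Suppose that $\Lambda$ is commensurable with a strong approximate lattice $\Lambda'$. For some finite $F$, we have $\Lambda\Lambda'\subset F\Lambda'^2$ and $\Lambda'\Lambda\subset F\Lambda^2$. So $\Lambda\cup\Lambda'$ is a locally finite approximate subgroup, and it is commensurable with $\Lambda$. The measure on the hull of $\Lambda'$ allows us to apply Theorem \ref{meyer2} to $\Lambda\cup\Lambda'$, and (ii) follows. \qed

\subsection{Proofs of the dynamical results}

\subsubsection{Proof of Theorem \ref{lagarias}}

If (ii) holds, then $P^{-1}P\subset F^{-1}S^{-1}SF$. The set $S^{-1}S$ is translation bounded by Lemma \ref{modelsets}. This property is preserved by left and right translations and by finite unions, so (i) holds.

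Assume (i), and let $Z$, $\sigma$ and $K$ be as in Section \ref{sec:energy}. We may assume that $\sigma(T)\subset K$. Fix a component $Z_1$, and let $(\Gamma_1,H,\tau)$ be the scheme given by Proposition \ref{lattice}. The compact set $K$ meets only finitely many components, and these are translates of $Z_1$. So $K\subset F_0K_1$, with $F_0\subset\Gamma$ finite and $K_1\subset Z_1$ compact. Choose a compact identity neighbourhood $W\subset H$ containing all $h$ for which $hK_1$ meets $K_1$, and let $S=\tau^{-1}(W)$.

For $y\in Y$, put $A_y=\{a\in\Gamma:a^{-1}\sigma(y)\in K_1\}$. If $\gamma\in y$, then $\gamma^{-1}\sigma(y)\in F_0K_1$. Hence $y\subset A_yF_0^{-1}$, and in particular $A_y$ is non-empty. If $a,b\in A_y$, then $a^{-1}b$ sends a point of $K_1$ into $K_1$. It therefore lies in $\Gamma_1$, and indeed in $S$. We conclude that $y\subset aSF_0^{-1}$ for any $a\in A_y$. By Lemma \ref{transverse}(ii), this proves (ii) with $F=F_0^{-1}$. \qed

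\subsubsection{Proof of Theorem \ref{doubling}}

Suppose that $P^{-1}P\subset S$ almost surely, where $S$ is a model set. Then $P'$ lies in a left translate of $S$, so $\iota_2\le\iota_S$. This is finite by Lemmas \ref{finite} and \ref{modelsets}.

Conversely, let $\iota_2<\infty$. Proposition \ref{shadow} and Lemma \ref{transverse}(ii) give (i) and (ii). It follows from (i) that $P^{-1}P\subset\tau^{-1}(I^{-1}I)$, and this set lies in a model set. \qed

\subsubsection{Proof of Theorem \ref{gap}}

(i) For $g\in G$, let $\eta(g)$ be the intensity of $P\cap Pg^{-1}$. We claim that $\{\eta>0\}$ is countable. Fix a compact identity neighbourhood $V$, and consider the pairs $(P,p)$ with $p\in P\cap V$. Give them the finite measure obtained from $\mu$ and counting measure. The event $pg\in P$ has measure $\eta(g)m_G(V)$. Suppose that $\eta>\varepsilon$ along an infinite sequence of distinct points $g$ in a compact set. Then some pair belongs to infinitely many of these events, which contradicts the local finiteness of $P$. The claim follows.

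Let $\Gamma$ be the countable group generated by $\{\eta>0\}$. The set $Pa^{-1}\cap Pb^{-1}$ has intensity $\eta(a^{-1}b)$. So if $A$ consists of $n$ points in different left cosets of $\Gamma$, then $\iota_A=n\iota$. Since $\iota_{P'}=\iota_2$ almost surely, $P'$ meets at most $\iota_2/\iota$ left cosets of $\Gamma$, and so does $P$. By ergodicity, the number of cosets met is a constant $N\le\iota_2/\iota$.

Let $P_1$ be the intersection of $P$ with one of these $N$ cosets, chosen uniformly at random. The law of $(P,P_1)$ is $G$-invariant. By the ergodicity of $\mu$, every invariant event for this pair has probability in $\frac1N\bZ$. So the law has at most $N$ ergodic components, and under each of them $P$ has law $\mu$.

Under each component, $P_1$ is an ergodic point process of countable type. Since $P_1\subset P$, its doubling intensity is at most $\iota_2$. By Theorem \ref{doubling}, $P_1$ almost surely lies in a left translate of a model set which depends only on the component. Thus each of the $N$ pieces of $P$ does so, which proves (i).

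(ii) We use the following theorem of Kemperman \cite{Ke}: if a unimodular locally compact group $H$ contains non-empty compact sets $A,B$ with $m_H(AB)<m_H(A)+m_H(B)$, then $H$ has a compact open subgroup.

If $\iota_2<2\iota$, then $N=1$, so $P$ has countable type. Theorem \ref{doubling} gives $m_H(II^{-1})<2m_H(I)$. By inner regularity, some compact $A\subset I$ satisfies $m_H(AA^{-1})<2m_H(A)$. So $H$ has a compact open subgroup $U$.

The graph of $\tau$ meets the open subgroup $G\times U$ in a lattice. As $U$ is compact, the projection $\tau^{-1}(U)$ is a lattice in $G$. Each set $hI$ is covered by finitely many cosets $\tau(\gamma)U$. By Theorem \ref{doubling}(i), $P$ is almost surely covered by finitely many left cosets of $\tau^{-1}(U)$. \qed

\section{Counterexamples from unions of cosets and from intervals}

\synopsis{We construct the three processes of Proposition \ref{examples}.}

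\subsection{Right translates are needed}

Let $G=\bR^2\rtimes SO(2)$ and $\Gamma_0=\bZ^2$. Choose a rotation $h$ for which $h^{-1}\Gamma_0h$ is not commensurable with $\Gamma_0$. Let $P=g(\Gamma_0\cup\Gamma_0h)$, where $g\Gamma_0$ is uniformly distributed in $G/\Gamma_0$. This process is ergodic, and
\[
P^{-1}P=\Gamma_0\cup\Gamma_0h\cup h^{-1}\Gamma_0\cup h^{-1}\Gamma_0h
\]
is translation bounded. Its square contains $\Gamma_0h^{-1}\Gamma_0h$, which is a non-discrete subgroup of $\bR^2$. By Lemma \ref{modelsets}, $P^{-1}P$ lies in no model set, and so $P$ lies in no left translate of one. Theorem \ref{doubling} now gives $\iota_2=\infty$.

\subsection{Left translates are needed}

Let $G=SL_2(\bR)$ and $\Gamma_0=SL_2(\bZ)$. Let $P=g_1\Gamma_0\cup g_2\Gamma_0$, where the two cosets are independent and uniformly distributed. The action on $G/\Gamma_0$ is mixing by the Howe--Moore theorem, so $P$ is ergodic. The set $PP'^{-1}$ is a union of four sets of the form $g_i\Gamma_0g_j'^{-1}$, so $\iota_2<\infty$. However, $P^{-1}P$ contains $g_1^{-1}g_2$. For any countable set $C$, the event $g_2\Gamma_0\subset g_1C\Gamma_0$ has probability zero. So $P$ does not have countable type.

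\subsection{The constant two is attained}

Let $G=H=\bR$ and $\Gamma=\bZ[\sqrt2]$, and let $\tau$ be Galois conjugation. Put
\[
P=\{g+\gamma: \gamma\in\Gamma,\ h+\tau(\gamma)\in[0,1]\},
\]
where $(g,h)$ is uniformly distributed modulo the graph of $\tau$. This is a factor of an irrational linear flow, so it is ergodic. The set $P-P'$ lies in a set of the same form with window $[-1,1]$, so $\iota_2\le2\iota$.

For $a>0$, the group $\Gamma\cap a\bZ$ is cyclic and $\tau$ is injective on it. So only finitely many of its elements satisfy $|\tau(\gamma)|\le1$, and each coset of $a\bZ$ meets the infinite set $P$ in finitely many points. Theorem \ref{gap}(ii) now shows that $\iota_2=2\iota$.

\appendix

\section{Basic facts about model sets}\label{app}

\synopsis{These facts are known, see \cite{BH,BHP}. We include the short proofs.}

\begin{lemma}\label{modelsets}
Let $(\Gamma,H,\tau)$ be a cut-and-project scheme over $G$.
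\begin{enumerate}
\item Its model sets are translation bounded and pairwise commensurable. Every finite product of them and their inverses lies in a model set.
\item Some model set of the scheme is a strong approximate lattice.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Model sets are locally finite because the graph of $\tau$ is discrete. The statement about products holds because $\tau$ is a homomorphism. For a model set $S$ and a compact set $K$, we then have $|S\cap gK|\le|S^{-1}S\cap K^{-1}K|<\infty$. If $W$ is compact and $W'$ has non-empty interior, then $W\subset\tau(F)W'$ for some finite $F\subset\Gamma$. Hence $\tau^{-1}(W)\subset F\tau^{-1}(W')$.

(ii) Take a symmetric non-negative $f\in C_c(H)$ with $f(e)=1$, and choose $t\in(0,1)$ such that $\{f=t\}$ is null. Put $W=\{f\ge t\}$. By (i), $S=\tau^{-1}(W)$ is a locally finite approximate subgroup.

Let $\Omega$ be the quotient of $G\times H$ by the graph of $\tau$, with its invariant probability measure. For the coset $\omega$ of $(g,h)$, put
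\[
P_\omega=\{g\gamma:\gamma\in\Gamma,\ h\tau(\gamma)\in W\}.
\]
This set is non-empty, it depends $G$-equivariantly on $\omega$, and it equals $S$ at the identity coset. For almost every $\omega$, the set $h\tau(\Gamma)$ misses the boundary of $W$, and at such points the map $\omega\mapsto P_\omega$ is continuous. The $G$-orbit of the identity coset is dense in $\Omega$, since $\tau(\Gamma)$ is dense in $H$. So $P_\omega$ lies in the hull of $S$ for almost every $\omega$, and its law is the required measure.
\end{proof}

\end{document}
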